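\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}

\title{The Indecomposable Modules in Characteristic Zero are Accessible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a finite dimensional algebra over an algebraically closed field $k$. Ringel has asked whether every indecomposable $\Lambda$-module of length $n\ge 2$ has an indecomposable submodule or factor module of length $n-1$. We show that the answer is yes if $k$ has characteristic zero. In characteristic $p$ we obtain the same conclusion provided neither the top nor the socle of the module is a direct sum of $p$ isomorphic modules. The second part contains consequences for length categories and for quivers.
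\end{abstract}

\subjclass[2020]{Primary 16G20, 16G60. Secondary 16D70, 14F20}
\keywords{Indecomposable modules, accessible modules, length categories, Euler characteristic, Kummer coverings}

\maketitle

\section{Introduction}

Since the days of the Brauer--Thrall conjectures, the lengths of the indecomposable modules have been a main concern of representation theory. In 2009, Bongartz \cite{B3} proved that over an algebraically closed field these lengths have no gaps. His proof reduces the problem to the minimal representation-infinite algebras, and it relies on the theory of multiplicative bases, ray categories and coverings. It prompted Ringel's classification \cite{R2} of the special biserial algebras of this kind. However, starting from an indecomposable module $M$ of length $n$, one obtains in this way an indecomposable module of length $n-1$ which need not have anything to do with $M$. Ringel \cite{R1,R2} therefore asked whether such a module can always be found as a submodule or a factor module of $M$. This is the problem to be discussed here.
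\medskip

Let us fix the terminology. Throughout, $k$ is an algebraically closed field, $\Lambda$ is a finite dimensional $k$-algebra, and modules are finite dimensional. Following \cite{R1}, an indecomposable module $M$ of length $n$ is called {\it accessible} provided there is a sequence
$$
 M_1,\ M_2,\ \dots,\ M_n=M
$$
of indecomposable modules such that $M_i$ has length $i$ and, for $i<n$, is a submodule or a factor module of $M_{i+1}$. The problem is to decide whether all indecomposable modules are accessible.

A positive answer is known for representation-finite algebras and for tame concealed algebras (Bongartz \cite{B1,B2}), for special biserial algebras (Ringel \cite{R2}), and for thin modules (Iovanov and Koffi \cite{IK}). Ringel \cite{R1} has shown that any length of an indecomposable module is also the length of an accessible one. Little is known for wild algebras. For the exceptional modules over a generalized Kronecker algebra, the first step from $M_n$ to $M_{n-1}$ is due to Ringel, and Peternell has checked the accessibility of the first four preprojective modules over the $3$-Kronecker algebra; for both results see \cite{P}. Over the field with two elements, there is a counterexample of length $5$, see \cite{R1}. In the introduction of \cite{B3}, Bongartz expresses the expectation that the general answer is negative also over algebraically closed fields.
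\medskip

We say that a semisimple module is {\it prime to the characteristic} provided some simple module occurs in it with a multiplicity which is non-zero in $k$. In characteristic zero, every non-zero semisimple module has this property. In characteristic $p$, it means that the module is not of the form $X^p$.

\begin{theorem}\label{main}
Let $M$ be an indecomposable module of length $n\ge 2$ whose top and socle are prime to the characteristic. Then $M$ has an indecomposable submodule or an indecomposable factor module of length $n-1$.
\end{theorem}

\begin{theorem}\label{access}
If $k$ has characteristic zero, then all indecomposable modules are accessible. If $k$ has characteristic $p>0$, then all indecomposable modules of length at most $p$ are accessible.
\end{theorem}

Thus Ringel's problem is solved in characteristic zero. In characteristic $p$, we do not settle the case of a module whose top or socle is of the form $X^p$.

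The proof uses neither coverings of algebras nor any classification. In particular, it yields a new proof of Bongartz's theorem in characteristic zero. It is indirect and does not tell which composition factor can be removed. In many cases, this information is given by the following criterion, or by its dual.

\begin{theorem}\label{criterion}
Let $M$ be an indecomposable module of length at least $2$ whose top is prime to the characteristic. Let $S$ be a simple module with
$$
 \dim\Ext^1(M,S)<\dim\Hom(S,M).
$$
Then there is a submodule $T\cong S$ of $M$ such that $M/T$ is indecomposable.
\end{theorem}

The first part of the paper contains the proofs. Here is the idea for Theorem \ref{main}. Let $P$ be a projective cover and $I$ an injective envelope of $M$. For any linear form $\omega$ on $\Hom(P,I)$, we look at the variety $U(\omega)$ of the pairs consisting of an epimorphism $f\colon P\to M$ and a monomorphism $g\colon M\to I$, both up to scalars, such that $\omega(gf)\neq0$. If all the factor modules of length $n-1$ decompose, then $U(\omega)$ has Euler characteristic zero for one class of linear forms. If all the submodules of length $n-1$ decompose, the same holds for the complementary class. But if $M$ is indecomposable, these Euler characteristics cannot all vanish.

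Several ingredients have well-known predecessors. Decomposable modules give rise to torus actions, and hence do not contribute to Euler characteristics; this principle underlies Riedtmann's Lie algebras \cite{Rie}. Our use of determinants in order to detect direct summands is a multiplicative counterpart of the trace criterion of Crawley-Boevey \cite[Theorem 3.3]{CB}. The final count is an instance of the inversion formula for the Radon transform of constructible functions \cite{S}; a Fourier transform also plays a role in the proof of Kac's theorem, see \cite{KR}.
\medskip

The second part extends the results to length categories and applies Theorem \ref{criterion} to quivers. It also contains an example which shows that a general choice of the simple submodule or of the maximal submodule may fail.

\bigskip\bigskip
\centerline{\large\bf Part I. The proofs}

\section{Preliminaries: Cohomology}

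A {\it variety} is a reduced separated scheme of finite type over $k$; it may be reducible or empty. Subvarieties and fibres are taken with their reduced structure. Given a vector space $V$, we denote by $\PP V$ the variety of its one-dimensional subspaces, and by $[v]$ the point given by a non-zero vector $v$.

An {\it affine bundle} is a Zariski locally trivial fibration whose fibre is an affine space. All the affine bundles which we need arise as follows. Given an algebraic family of hyperplanes $H_b\subset \PP V$, with $b$ in a variety $B$, the pairs $(b,[v])$ with $[v]\notin H_b$ form an affine bundle over $B$.

Fix a prime $\ell$ which is invertible in $k$. We write $H^*_c(X)$ for the cohomology with compact support and with coefficients in $\Ql$, and
$$
 \chi(X)=\sum\nolimits_i(-1)^i\dim H^i_c(X).
$$
For $k=\mathbb C$, the reader may use the classical topology instead. We need the following standard facts, where $\mathcal F$ denotes a local system on $X$. For (C1) to (C3), as well as for Poincar\'e duality, we refer to \cite{D1}.
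\medskip

(C1) If $Y$ is closed in $X$, there is a long exact sequence relating $H^*_c(X\setminus Y,\mathcal F)$, $H^*_c(X,\mathcal F)$ and $H^*_c(Y,\mathcal F)$. In particular, $\chi$ is additive. Also, $\chi(X\times X')=\chi(X)\chi(X')$.

(C2) If $X\to B$ is a morphism such that $H^*_c(X_b,\mathcal F)=0$ for all its fibres $X_b$, then $H^*_c(X,\mathcal F)=0$. (This is proper base change, together with the Leray spectral sequence.)

(C3) If $\varphi\colon X'\to X$ is an affine bundle with fibre of dimension $r$, then $H^i_c(X',\varphi^*\mathcal F)\cong H_c^{i-2r}(X,\mathcal F)$. In particular, $\chi(X')=\chi(X)$.

(C4) A connected algebraic group acting on $X$ acts trivially on $H^*_c(X)$, see \cite[6.4, 6.5]{DL}.

(C5) Let $\sigma$ be a fixed point free automorphism of $X$ whose order is finite and invertible in $k$. Then the alternating sum of the traces of $\sigma$ on the spaces $H^i_c(X)$ is zero, see \cite[3.2]{DL}. (In characteristic zero, this is the classical Lefschetz formula for periodic maps.)
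\medskip

The next lemma is also well-known. Since it is crucial for us, we include the proof.

\begin{lemma}\label{injective}
Let $\varphi\colon Z'\to Z$ be proper and surjective, with $Z$ smooth. Then $\varphi^*\colon H^*_c(Z)\to H^*_c(Z')$ is injective.
\end{lemma}

\begin{proof}
We can assume that $Z$ is irreducible, say of dimension $d$. Let $Z''\subseteq Z'$ be the closure of a closed point of the generic fibre. Then $Z''$ is irreducible of dimension $d$, and the restriction $\rho\colon Z''\to Z$ is proper and surjective. The trace maps identify $\rho^*\colon H^{2d}_c(Z)\to H^{2d}_c(Z'')$ with the multiplication by the degree of $\rho$, thus this map is injective.

Let $0\ne a\in H^i_c(Z)$. By Poincar\'e duality, there is $b\in H^{2d-i}(Z)$ with $a\cup b\neq0$. It follows that $\rho^*a\cup\rho^*b\neq 0$. Thus $\rho^*a\neq0$, and therefore $\varphi^*a\ne0$.
\end{proof}

\section{Acyclic varieties}\label{acyclic}

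In Sections \ref{acyclic} to \ref{forms}, {\it $M$ is an indecomposable module of length at least $2$ whose top is prime to the characteristic,} and $P$ is a projective cover of $M$. We let $S$ run through the isomorphism classes of the simple modules.

Choose integers $a_S\ge1$ and put, for any module $X$,
$$
 w(X)=\sum\nolimits_S a_S\dim\Hom(X,S).
$$
The function $w$ is additive on direct sums and positive on non-zero modules. We choose the numbers $a_S$ in such a way that
$$
 N=w(M)
$$
is invertible in $k$. This is possible: if taking all $a_S=1$ does not work, put $a_S=2$ for one module $S$ such that $\dim\Hom(M,S)$ is non-zero in $k$.

A homomorphism $f\colon P\to M$ induces linear maps $\Hom(M,S)\to\Hom(P,S)$ between vector spaces of the same dimension. After fixing bases, we can form their determinants $\delta_S(f)$. Then
$$
 \delta(f)=\prod\nolimits_S\delta_S(f)^{a_S}
$$
is a homogeneous polynomial of degree $N$ on $\Hom(P,M)$, and $\delta(f)\ne0$ if and only if $f$ is surjective. Let
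\begin{align*}
 E&=\{[f]\in\PP\Hom(P,M)\mid f \text{ is surjective}\},\\
 \widetilde E&=\{f\in\Hom(P,M)\mid \delta(f)=1\}.
\end{align*}
Since $N$ is invertible in $k$, the map $\widetilde E\to E$ is an \'etale Galois covering. Its group is the group $\mu_N$ of the $N$-th roots of unity in $k$, acting by scalar multiplication. We fix an injective character $\theta\colon\mu_N\to\Ql^{\,\times}$.

Let $X$ be a variety {\it over} $E$; this means that a morphism $X\to E$ is given. In all our applications, it will be the obvious projection. The group $\mu_N$ acts freely on $\widetilde X=X\times_E\widetilde E$, with quotient $X$. We call $X$ {\it acyclic} provided $\theta$ does not occur in $H^*_c(\widetilde X)$.

Equivalently, $H^*_c(X,\mathcal L)=0$. Here, $\mathcal L$ is the pull-back to $X$ of the $\theta$-component of the direct image of the constant sheaf under $\widetilde E\to E$; it is a local system of rank one.

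\begin{lemma}\label{rules}
Let $X$ be a variety over $E$.

{\rm(a)} Let $Y$ be closed in $X$. If two of the varieties $X$, $Y$, $X\setminus Y$ are acyclic, so is the third.

{\rm(b)} If there is a morphism $X\to B$ with acyclic fibres, then $X$ is acyclic.

{\rm(c)} An affine bundle over $X$ is acyclic if and only if $X$ is acyclic.

{\rm(d)} Let $X'\to X$ be proper and surjective, with $X$ smooth. If $X'$ is acyclic, then $X$ is acyclic.

{\rm(e)} If $X$ is acyclic, then $\chi(X)=0$.
\end{lemma}

\begin{proof}
The first three assertions follow from (C1), (C2), (C3), applied to $\mathcal L$. In (d), the variety $\widetilde X$ is smooth and $\widetilde X'\to\widetilde X$ is proper, surjective and $\mu_N$-equivariant, thus Lemma \ref{injective} applies.

For (e), consider the virtual representation $\sum_i(-1)^iH^i_c(\widetilde X)$ of $\mu_N$. By (C5), it is a multiple of the regular representation, so that all characters occur in it with the same multiplicity. For the trivial character, this multiplicity is $\chi(X)$. For $\theta$, it is zero.
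\end{proof}

\section{Decomposable factor modules}\label{torus}

Let $T$ be a simple submodule of $M$ and $\pi\colon M\to M/T$ the projection. Note that $T\subseteq\rad M$, since otherwise $T$ would be a direct summand of $M$. Assume that
$$
 M/T=M'\oplus M''
$$
with non-zero modules $M',M''$. For $z\in k^\times$, let $\gamma(z)$ be the automorphism of $M/T$ which is the multiplication by $z$ on $M'$ and the identity on $M''$.

Since $P$ is projective, the map $\Hom(P,M)\to\Hom(P,M/T)$ is surjective. Thus we can choose a vector space decomposition $\Hom(P,M)=H'\oplus H''$, where $H''$ is the inverse image of $\Hom(P,M'')$, and $H'$ maps isomorphically onto $\Hom(P,M')$. We let $k^\times$ act on $\Hom(P,M)$ by
$$
 z*(f'+f'')=zf'+f''\qquad(f'\in H',\ f''\in H'').
$$
Then
\begin{equation}\label{lift}
 \pi\circ(z*f)=\gamma(z)\,\pi f .
\end{equation}
Since $T\subseteq \rad M$, we have $\Hom(M,S)=\Hom(M',S)\oplus\Hom(M'',S)$ for all $S$. Therefore
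\begin{equation}\label{weight}
 \delta(z*f)=z^c\,\delta(f),\qquad\text{where } c=w(M') \text{ and } 0<c<N.
\end{equation}
In particular, we obtain an action of $k^\times$ on $E$.

\begin{lemma}\label{key}
Let $X$ be a variety over $E$. Assume that $k^\times$ acts on $X$ and that $X\to E$ is equivariant for the action $*$. Then $X$ is acyclic. In particular, $E$ is acyclic.
\end{lemma}

\begin{proof}
The points of $\widetilde X$ are the pairs $(x,f)$ such that $\delta(f)=1$ and $x$ is mapped to $[f]$. By \eqref{weight}, the formula
$$
 z\cdot(x,f)=\bigl(z^Nx,\ z^{-c}\,(z^N*f)\bigr)
$$
defines an action of $k^\times$ on $\widetilde X$. A primitive $N$-th root of unity $\zeta$ sends $(x,f)$ to $(x,\zeta^{-c}f)$. By (C4), the covering transformation $\zeta^{-c}$ acts trivially on $H^*_c(\widetilde X)$. But $0<c<N$, thus $\theta(\zeta^{-c})\neq1$. It follows that $\theta$ does not occur.
\end{proof}

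\section{Proof of Theorem \ref{criterion}}

The proof is a simple model for the arguments of the next section. We first note that $\End(M)=k\oplus\rad\End(M)$, thus
\begin{equation}\label{aut}
 \Aut(M)/k^\times\cong 1+\rad\End(M)\quad\text{is an affine space.}
\end{equation}

Let $S$ be as in the theorem, and assume that $M/T$ is decomposable for all submodules $T\cong S$. There is at least one such submodule, thus $E$ is acyclic, by Lemma \ref{key}.

Take a minimal projective presentation $P_1\xrightarrow{u}P\to M\to 0$. By minimality, $\Hom(P_1,S)\cong\Ext^1(M,S)$. The closed subset
$$
 E_0=\{[f]\in E\mid fu=0\}
$$
is isomorphic to $\Aut(M)/k^\times$. Therefore $\chi(E_0)=1$, and $E_0$ is not acyclic. In order to get a contradiction, it is sufficient to show that $E\setminus E_0$ is acyclic. By Lemma \ref{rules}(c), we may deal instead with the smooth variety
$$
 Z=\{([\eta],[f])\in\PP\bigl(\Hom(P_1,M)^*\bigr)\times E\mid \eta(fu)\ne0\},
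$$
since it is an affine bundle over $E\setminus E_0$. Consider the closed subset
$$
 Z'=\{([t],[\eta],[f])\in\PP\Hom(S,M)\times Z\mid \eta(tv)=0\text{ for all }v\in\Hom(P_1,S)\}.
$$
The projection $Z'\to Z$ is proper. It is surjective, since for given $\eta$ we impose $\dim\Ext^1(M,S)$ linear conditions on the element $t$ of $\Hom(S,M)$.

Now fix $[t]$, let $T$ be the image of $t$, and use the notation of Section \ref{torus}. The condition on $\eta$ says that $\eta$ vanishes on $\Hom(P_1,T)$, thus that it is a linear form on $\Hom(P_1,M/T)$. Hence the fibre of $Z'$ over $[t]$ is
$$
 \{([\eta],[f])\in\PP\bigl(\Hom(P_1,M/T)^*\bigr)\times E\mid\eta(\pi fu)\ne0\}.
$$
Let $z\in k^\times$ send $f$ to $z*f$ and $\eta$ to the linear form $h\mapsto\eta(\gamma(z)^{-1}h)$. By \eqref{lift}, the value $\eta(\pi fu)$ is not changed. Thus the fibre is acyclic, by Lemma \ref{key}. Lemma \ref{rules}(b) shows that $Z'$ is acyclic, and (d) shows that $Z$ is acyclic. This completes the proof. \qed

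\section{Linear forms on $\Hom(P,I)$}\label{forms}

In this section, we assume in addition that {\it $M/T$ is decomposable for every simple submodule $T$ of $M$.} In particular, $E$ is acyclic.

Let $I$ be an injective envelope of $M$ and put
$$
 V=\Hom(P,I),\qquad \overline F=\PP\Hom(M,I),\qquad
 F=\{[g]\in\overline F\mid g\text{ is injective}\}.
$$
If $f\colon P\to M$ is surjective and $g\colon M\to I$ is non-zero, then $gf$ is non-zero and has the same image as $g$. Thus composition defines a morphism
$$
 m\colon\overline F\times E\to\PP V.
$$

\begin{lemma}\label{kills}
Let $T$ be a simple submodule of $M$ and $\Sigma$ a locally closed subset of $\PP V$. Then
$$
 X(T,\Sigma)=\{([g],[f])\in m^{-1}(\Sigma)\mid g(T)=0\}
$$
is acyclic.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{torus} and write $g=\bar g\pi$. Let $z\in k^\times$ send $g$ to $\bar g\gamma(z)^{-1}\pi$ and $f$ to $z*f$. By \eqref{lift}, the composition $gf$ is not changed. We obtain an action on $X(T,\Sigma)$, and Lemma \ref{key} applies.
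\end{proof}

\begin{lemma}\label{fibres}
Let $x\in V$ be a non-zero map whose image has smaller length than $M$. Then $m^{-1}([x])$ is acyclic.
\end{lemma}

\begin{proof}
Let $Y$ be the image of $x$, and $Z=m^{-1}([x])$. If $([g],[f])\in Z$, then $g$ has image $Y$.

First, we show that $Z$ is smooth. Let $B$ be the open subset of $\PP\Hom(M,Y)$ given by the epimorphisms. For $[g]\in B$, the map $\Hom(P,M)\to\Hom(P,Y)$ induced by $g$ is surjective. Therefore the subspaces
$$
 \{f\in\Hom(P,M)\mid gf\in kx\}
$$
have constant dimension and form a vector bundle on $B$. The variety $Z$ is the open subset of the corresponding projective bundle where $f$ is surjective. Thus it is smooth.

The simple submodules of $M$ are the points of the projective variety $G=\bigsqcup_S\PP\Hom(S,M)$. Let
$$
 Z'=\{(T,[g],[f])\in G\times Z\mid g(T)=0\}.
$$
The projection $Z'\to Z$ is proper. It is surjective, since a map $M\to Y$ cannot be injective. The fibre of $Z'\to G$ over $T$ is $X(T,\{[x]\})$, and this variety is acyclic by Lemma \ref{kills}. Now use Lemma \ref{rules}(b) and (d).
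\end{proof}

For a linear form $\omega$ on $V$, let
$$
 U(\omega)=\{([g],[f])\in F\times E\mid\omega(gf)\ne0\}.
$$

\begin{proposition}\label{vanishing}
The variety $U(\omega)$ is acyclic in each of the following two cases.

{\rm(i)} There is no epimorphism $f\colon P\to M$ such that $\omega(gf)=0$ for all $g\in\Hom(M,I)$.

{\rm(ii)} There is a monomorphism $g_0\colon M\to I$ such that $\omega(g_0f)=0$ for all $f\in\Hom(P,M)$.
\end{proposition}

\begin{proof}
Let $\Sigma=\{[x]\in\PP V\mid\omega(x)\neq0\}$ and $\overline U=m^{-1}(\Sigma)$. Then $U(\omega)$ is open in $\overline U$. Its complement is the union of the fibres $m^{-1}([x])$, where $[x]\in\Sigma$ and the image of $x$ has smaller length than $M$. By Lemma \ref{fibres} and Lemma \ref{rules}(b), this complement is acyclic. Thus $U(\omega)$ is acyclic if and only if $\overline U$ is acyclic.

Now $\overline U$ is an affine bundle over the open subset
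$$
 E(\omega)=\{[f]\in E\mid\omega(gf)\neq0\text{ for some }g\in\Hom(M,I)\}
$$
of $E$. Hence it remains to show that $E(\omega)$ is acyclic.

In case (i), we have $E(\omega)=E$, and we are done.

In case (ii), the value $\omega(gf)$ depends only on the class of $g$ modulo $kg_0$. Choose a vector space complement $C$ of $kg_0$ in $\Hom(M,I)$. Then also the smooth variety
$$
 Z=\{([g],[f])\in\PP C\times E\mid\omega(gf)\neq0\}
$$
is an affine bundle over $E(\omega)$, so it is sufficient to show that $Z$ is acyclic. Fix a simple module $S$ which occurs in the socle of $M$, and put
$$
 Z'=\{([t],[g],[f])\in\PP\Hom(S,M)\times Z\mid gt\in k\,g_0t\}.
$$
Since $g_0t$ is never zero, the condition says that $gt$ and $g_0t$ are linearly dependent. Thus $Z'$ is a closed subset, and the projection $Z'\to Z$ is proper.

The linear map $\Hom(S,g_0)\colon\Hom(S,M)\to\Hom(S,I)$ is bijective, since $I$ is an injective envelope of $M$. For any $g$, the endomorphism $\Hom(S,g_0)^{-1}\Hom(S,g)$ of $\Hom(S,M)$ has an eigenvector $t$, and then $gt\in k\,g_0t$. This shows that $Z'\to Z$ is surjective.

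Finally, fix $[t]$ and let $T$ be the image of $t$. In the vector space of all maps $g\colon M\to I$ with $gt\in k\,g_0t$, the line $kg_0$ has the two complements
$$
 \{g\in C\mid gt\in k\,g_0t\}\qquad\text{and}\qquad\{g\in\Hom(M,I)\mid g(T)=0\}.
$$
The projection along $kg_0$ is an isomorphism from the first onto the second, and it does not change $\omega(gf)$. Therefore the fibre of $Z'$ over $[t]$ is isomorphic to $X(T,\Sigma)$, as a variety over $E$. By Lemma \ref{kills}, it is acyclic. Lemma \ref{rules}(b) and (d) show that $Z$ is acyclic.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{access}}

Let $M$ be as in Theorem \ref{main}. We assume that all submodules and all factor modules of length $n-1$ are decomposable, and we derive a contradiction.

\subsection*{Duality}
Section \ref{forms} applies to $M$. It also applies to the $\Lambda^{\rm op}$-module $DM=\Hom_k(M,k)$, since the top of $DM$ is dual to the socle of $M$, and the factor modules of $DM$ are dual to the submodules of $M$.

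The module $DM$ has the projective cover $DI$ and the injective envelope $DP$. If we identify $\Hom(DI,DP)$ with $V$, then passing from $M$ to $DM$ interchanges $E$ and $F$, and does not change $U(\omega)$. In particular, we have a notion of acyclicity for varieties over $F$, and Lemma \ref{rules} holds for it as well.

Let $\mathcal D\subseteq\PP(V^*)$ be the set of all $[\omega]$ which satisfy condition (ii) of Proposition \ref{vanishing}. It is the image of a closed subset of $\PP(V^*)\times F$, thus it is constructible. Condition (i) for the module $DM$ says precisely that $[\omega]\notin\mathcal D$. Therefore:
\medskip

($*$) {\it If $[\omega]\in\mathcal D$, then $U(\omega)$ is acyclic as a variety over $E$. If $[\omega]\notin\mathcal D$, then $U(\omega)$ is acyclic as a variety over $F$.}

\subsection*{Counting in two ways}
Fix an epimorphism $f_1\colon P\to M$ and a monomorphism $g_1\colon M\to I$, and let $x=g_1f_1$. Put
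\begin{align*}
 \Pi&=\{[\omega]\in\PP(V^*)\mid\omega(x)=0\},\\
 \mathcal U&=\{([\omega],[g],[f])\in\Pi\times F\times E\mid\omega(gf)\ne0\}.
\end{align*}

First, we project $\mathcal U$ to $\Pi$; the fibres are the varieties $U(\omega)$. Write $\Pi$ as a disjoint union of finitely many locally closed subsets, each of which is contained in $\mathcal D$ or disjoint from $\mathcal D$. By ($*$) and Lemma \ref{rules}(b), the inverse image in $\mathcal U$ of such a subset is acyclic over $E$ or acyclic over $F$. In both cases, its Euler characteristic is zero, by Lemma \ref{rules}(e). Adding up, we get
$$
 \chi(\mathcal U)=0.
$$

Second, we project $\mathcal U$ to $F\times E$. Given $([g],[f])$, the condition $\omega(gf)=0$ defines a hyperplane in $\Pi$, unless $gf\in kx$; in the latter case it holds for all $[\omega]\in\Pi$. Thus $\mathcal U$ is an affine bundle over the complement of
$$
 Z=\{([g],[f])\in F\times E\mid gf\in kx\}.
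$$
If $([g],[f])\in Z$, then $g$ and $g_1$ have the same image. Hence $g=g_1a$ for an automorphism $a$ of $M$, and $[f]=[a^{-1}f_1]$. Conversely, any automorphism yields a point of $Z$. Thus $Z\cong\Aut(M)/k^\times$, and $\chi(Z)=1$ by \eqref{aut}. Since $E$ is acyclic, we have $\chi(E)=0$. It follows that
$$
 \chi(\mathcal U)=\chi(F)\chi(E)-\chi(Z)=-1.
$$
This contradiction proves Theorem \ref{main}. \qed

\subsection*{Accessibility}
Let $M$ be indecomposable of length $n\ge2$. Then its top and its socle are non-zero and of length less than $n$. If $k$ has characteristic zero, or characteristic $p\ge n$, both are prime to the characteristic. Theorem \ref{access} now follows from Theorem \ref{main} by induction on $n$. \qed

\bigskip\bigskip
\centerline{\large\bf Part II. Consequences and an example}

\section{Length categories}

A finite dimensional module $M$ over an arbitrary $k$-algebra $A$ has the same subquotients, and these have the same endomorphisms, whether we work over $A$ or over the image of $A$ in $\End_k(M)$. Thus our theorems apply to the finite dimensional representations of any group, Lie algebra or quiver. More generally, we have the following.

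\begin{corollary}\label{length}
Assume that $k$ has characteristic zero. Let $\mathcal A$ be a $k$-linear abelian category whose simple objects have endomorphism ring $k$. Then any indecomposable object $M$ of finite length is accessible. In particular, $M$ has indecomposable subquotients of all smaller positive lengths.
\end{corollary}

\begin{proof}
Let $\langle M\rangle$ be the full subcategory of the subquotients of finite direct sums of copies of $M$. It is abelian and its objects have finite length. By induction on the length, its spaces of homomorphisms are finite dimensional. A result of Gabber \cite[Proposition 2.14]{D2} asserts that under these conditions $\langle M\rangle$ has a projective generator. Hence it is equivalent to the module category of a finite dimensional $k$-algebra, and Theorem \ref{access} applies.
\end{proof}

In characteristic zero, this strengthens Theorem 1 and Corollary 1 of \cite{B3}, which assert that the smaller lengths occur somewhere in the category. We see that the lengths of the indecomposable objects have no gaps in any class which is closed under subobjects and factor objects.

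\section{Quivers}

Let $Q$ be a finite quiver without oriented cycles. We denote by $S(i)$ the simple module at the vertex $i$, by $e_i$ its dimension vector, and by $(-,-)$ the symmetrized Euler form.

\begin{corollary}\label{quiver}
Assume that $k$ has characteristic zero. Let $M$ be an indecomposable, non-simple $kQ$-module with dimension vector $\alpha$, and let $i$ be a vertex with $(\alpha,e_i)>0$. Then $M$ has an indecomposable submodule or factor module with dimension vector $\alpha-e_i$.
\end{corollary}

\begin{proof}
With $S=S(i)$, the number $(\alpha,e_i)$ is the sum of
$$
 \dim\Hom(S,M)-\dim\Ext^1(M,S)\quad\text{and}\quad\dim\Hom(M,S)-\dim\Ext^1(S,M).
$$
If the first difference is positive, apply Theorem \ref{criterion} to $M$. If the second one is positive, apply it to $DM$.
\end{proof}

For a real root $\alpha$, we have $(\alpha,\alpha)=2$, thus such a vertex always exists. Suppose that $(\alpha,e_i)=1$. Then $\alpha-e_i$ is the reflection of $\alpha$ at $i$, and by Kac's theorem (see \cite{KR}) there is a unique indecomposable module with this dimension vector. The corollary shows that it is a submodule or a factor module of $M$. Note that $i$ need not be a sink or a source, and that $M$ need not be exceptional.

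\section{An example}

Consider the Kronecker quiver, with source $1$ and sink $2$. For $d\ge2$, let $M$ be the preprojective module with dimension vector $(d,d+1)$. Its two vector spaces consist of the homogeneous polynomials in $x,y$ of degree $d-1$ and of degree $d$, and the arrows act as the multiplications by $x$ and by $y$.

The maximal submodules of $M$ have dimension vector $(d-1,d+1)$, thus all of them are decomposable. A simple submodule $T$ is spanned by a polynomial $t$ of degree $d$. After a change of variables, we can assume that $y$ does not divide $t$. Then $M/T$ is given by the vector space $k[x]/(t(x,1))$ at both vertices, with the multiplication by $x$ and the identity as the two maps. Therefore {\it $M/T$ is indecomposable if and only if $t$ is a power of a linear form.}

We have $\dim\Ext^1(M,S(2))=d-1$ and $\dim\Hom(S(2),M)=d+1$, in accordance with Theorem \ref{criterion}. But the submodules $T$ provided by this theorem form only a curve in the projective space $\PP^d$ of all simple submodules. Thus neither a general maximal submodule nor a general simple submodule gives the required indecomposable module.
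\medskip

The example also illustrates the limit of the method. The assumption on the characteristic was used only once, namely in order to obtain the \'etale covering $\widetilde E\to E$. If $d=p$ is the characteristic of $k$, then $E=\mathrm{PGL}_p$, and $N$ is divisible by $p$ for any choice of the numbers $a_S$, so that this map is inseparable. The conclusion of Theorem \ref{main} still holds for this particular module, as we have just seen. Whether it holds for all indecomposable modules in positive characteristic remains open.

\frenchspacing
\end{document}
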